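\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\map}{map}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ol}{\overline}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{A non-nilpotent localization of a finite $p$-group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, for every prime $p$, a localization of a group of order $p^4$ that contains non-abelian free subgroups. This answers in the negative Farjoun's questions of whether localizations of finite $p$-groups are surjective and whether localizations preserve nilpotent groups and nilpotent spaces. The method also characterizes the finite $p$-groups all of whose quotients have only surjective localizations.
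\end{abstract}

\maketitle

\section{Introduction}
Starting from the theory of localizations of spaces \cite{Far96}, several authors have studied which properties survive under an arbitrary idempotent functor; see the survey \cite{Cas00}. In the category of groups, a homomorphism $\eta\colon G\to H$ is a localization if every homomorphism $G\to H$ extends uniquely to an endomorphism of $H$. Abelian groups, rings and modules are all preserved. Results of this kind were explained by means of operads in \cite{CGMV} and by Guti\'errez and Vogt \cite{GV12}. A localization map $\eta\colon X\to LX$ has an endomorphism operad, with projections
$$
\xymatrix{\End(X) & \End(\eta)\ar[l]_-{\beta}\ar[r]^-{\alpha} & \End(LX),}
$$
and under mild hypotheses $\beta$ is a trivial fibration. Operad actions on $X$ can therefore be lifted along $\beta$ and passed to $LX$. Guti\'errez and Vogt applied this to an operad whose only term is a monoid $R$, in valence one, to show that $LX$ inherits the $R$-module structures of $X$ \cite[Theorem 5.4]{GV12}.

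Nilpotence has resisted such arguments. Farjoun asked whether localizations preserve nilpotent groups and nilpotent spaces, and whether every localization of a finite $p$-group is surjective; see \cite{Cas00}, \cite{Asc04}, \cite{AIP21}. Groups of class at most two are preserved, by work of Dwyer--Farjoun and Libman \cite{Lib00a}, \cite{Cas00}. Aschbacher obtained further partial results \cite{Asc04}. Akhtiamov, Ivanov and Pavutnitskiy answered both questions on groups affirmatively for right exact localizations \cite{AIP21}. The dual question, on cellular covers of nilpotent groups, has a positive answer \cite{FGS07}. To our knowledge the general questions have remained open.

One can look for a counterexample among the constructions that give infinite localizations of finite simple groups \cite{Lib00b}, \cite{GRS02}, \cite{Prz08}. These do not apply to a $p$-group $G$ as they stand. The centre of $G$ has to remain central in $H$, and the non-injective endomorphisms of $G$ have to extend to $H$ along with the automorphisms.

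Here we give a construction that meets these requirements. If $R$ is the monoid of all endomorphisms of $G$, then every localization of $G$ is an $R$-module in a unique way. Conversely, an inclusion $G\subset H$ with this property is a localization as soon as every homomorphism $G\to H$ is conjugate to one with values in $G$. The group $H$ that we construct is such an $R$-module. It is a product $KG$, where $K$ is a perfect group on which the non-injective elements of $R$ act as zero. The groups $K$ and $G$ intersect in a subgroup that is central in $K$ but not in $G$, and this forces the module structure to be unique. We state these facts in terms of the map $\beta$ and operads of valence one, as in \cite{GV12}. The model structure of that paper is not needed, since our sets of morphisms are discrete. Amalgams were used to build localizations in \cite{Prz08}, and perfect central extensions in \cite{RSV06}.

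We use this construction to give, for every prime $p$ and every $k\ge 3$, a group of order $p^{k+1}$ and class $k$ with a finitely presented localization that contains non-abelian free subgroups (Corollary~\ref{cor:main}). For $p=2$ these are the generalized quaternion groups of order at least $16$. The bound on $k$ is optimal, and passing to classifying spaces gives a nilpotent space with a non-nilpotent homotopical localization. More generally, let $N(Q)$ denote the intersection of the kernels of the non-injective endomorphisms of a group $Q$. We prove that all localizations of all quotients $Q$ of a finite $p$-group are surjective if and only if $N(Q)$ is central in $Q$ for each of them (Theorem~\ref{thm:char}).

\section{Localizations and endomorphism operads}
In this section we fix terminology, recall the transfer of operad actions in the case of groups, and prove a partial converse. We write $c_g$ for the conjugation $x\mapsto gxg^{-1}$, $G'$ for the commutator subgroup of $G$, and $Z_i(G)$ for its upper central series, with $Z_0(G)=1$ and $Z_1(G)=Z(G)$.

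\subsection{Localizations of groups}
A homomorphism $\eta\colon G\to H$ is a \emph{localization} if
$$
\eta^*\colon \Hom(H,H)\longrightarrow \Hom(G,H)
$$
is bijective. A \emph{localization functor} $L$ is the reflection onto a full reflective subcategory of the category of groups, closed under isomorphisms, whose objects are called \emph{local}. Local groups are closed under limits. In particular, they are closed under products and under kernels of homomorphisms between them. The unit $G\to LG$ of a localization functor is a localization, and every localization arises in this way \cite{Cas00}.

\subsection{The endomorphism operad of a homomorphism}
The endomorphism operad of a group $G$ is the operad in sets with $\End(G)(s)=\Hom(G^s,G)$. For a homomorphism $\eta\colon G\to H$, the operad $\End(\eta)$ is given by the pullbacks
$$
\xymatrix{
\End(\eta)(s)\ar[r]^-{\alpha}\ar[d]_{\beta} & \Hom(H^s,H)\ar[d]\\
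\Hom(G^s,G)\ar[r] & \Hom(G^s,H);
}
$$
see \cite[Theorem 3.5]{BM03}. Its elements are the pairs $(r,\varphi)$ with $\varphi\circ\eta^s=\eta\circ r$. The next statement is the discrete form of \cite[Theorem 5.2]{GV12}.

\begin{proposition}\label{prop:transfer}
If $\eta$ is a localization, then $\beta\colon\End(\eta)\to\End(G)$ is an isomorphism. Hence every action of an operad on $G$ extends to a unique action on $H$ for which $\eta$ is a map of algebras.
\end{proposition}
\begin{proof}
It is enough to see that the right vertical map is bijective. A homomorphism out of an $s$-fold product is a family of $s$ homomorphisms with pairwise commuting images. So let $f,g\colon G\to H$ have commuting images, and let $\tilde f,\tilde g$ be their extensions to $H$. For $x\in G$, both $c_{g(x)}\tilde f$ and $\tilde f$ extend $f$, so they are equal. Thus $\tilde f(H)$ commutes with $g(G)$. For $h\in H$, both $c_{\tilde f(h)}\tilde g$ and $\tilde g$ then extend $g$, so $\tilde f(H)$ commutes with $\tilde g(H)$.
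\end{proof}

If $R$ is a monoid, an algebra in groups over the operad with $R$ in valence one and no other operations is a group on which $R$ acts by endomorphisms. We call it an \emph{$R$-module}. Taking $R=\End(G)(1)$, we see that every localization of $G$ is an $R$-module. This part of the structure is enough to recognize localizations.

\begin{proposition}\label{prop:converse}
Let $\eta\colon G\to H$ be the inclusion of a subgroup. Suppose that:
\begin{itemize}
\item[{\rm (i)}] The map $\beta\colon\End(\eta)(1)\to\End(G)(1)$ is bijective.
\item[{\rm (ii)}] The image of every homomorphism $G\to H$ is conjugate in $H$ to a subgroup of $G$.
\end{itemize}
Then $\eta$ is a localization.
\end{proposition}
\begin{proof}
By (ii), any $f\colon G\to H$ has the form $c_h\eta r$ with $h\in H$ and $r\in\End(G)(1)$. An endomorphism $\varphi$ of $H$ extends $f$ if and only if $(r,c_h^{-1}\varphi)$ lies in $\End(\eta)(1)$. By (i) there is exactly one such $\varphi$.
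\end{proof}

\subsection{Singular endomorphisms}
\begin{definition}
An endomorphism of a finite group $G$ is \emph{singular} if it is not an automorphism. We denote by $N(G)$ the intersection of the kernels of all singular endomorphisms of $G$.
\end{definition}

Composing a singular endomorphism with an automorphism gives a singular endomorphism. Hence $N(G)$ is a characteristic subgroup.

\begin{lemma}\label{lem:N}
Let $G$ be a non-abelian finite $p$-group. Then $N(G)\subset G'$. If $N(G)$ is not central, then $N(G)\cap Z_2(G)$ is abelian, characteristic in $G$, and not central.
\end{lemma}
\begin{proof}
The group $G/G'$ is a product of cyclic groups, and each factor is isomorphic to a subgroup of $G$. The resulting endomorphisms of $G$ are singular, and their kernels intersect in $G'$. If $N(G)$ is not central, its image in $G/Z(G)$ is a non-trivial normal subgroup, so it meets the centre of $G/Z(G)$ non-trivially. Hence $N(G)\cap Z_2(G)$ is not central. It is abelian because $G'$ commutes with $Z_2(G)$.
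\end{proof}

\begin{example}\label{ex:groups}
Let $\zeta$ be a primitive $p$th root of unity, let $\pi=1-\zeta$, and let $k\ge 3$. The additive group $B=\Z[\zeta]/(\pi^k)$ has order $p^k$, and its element $\pi^{k-1}$ is fixed under multiplication by $\zeta$. So there is a cyclic extension
$$
G_{p,k}=\langle B,\sigma\mid \sigma b\sigma^{-1}=\zeta b \text{ for } b\in B,\ \ \sigma^p=\pi^{k-1}\rangle
$$
of order $p^{k+1}$. For $p=2$ it is a generalized quaternion group. The lower central series of $G_{p,k}$ continues with $\pi B,\pi^2B,\ldots$, so the class is $k$. The centre is $\pi^{k-1}B$, which has order $p$ and therefore lies in every non-trivial normal subgroup.

If $b\in B$ and $p\nmid j$, then $1+\zeta^j+\cdots+\zeta^{j(p-1)}=0$, and so
$$
(b\sigma^j)^p=\sigma^{jp}
$$
is a generator of the centre. In particular, all elements of order $p$ lie in $B$. A singular endomorphism kills the centre, so it sends every element outside $B$ to an element of order dividing $p$. The elements outside $B$ generate the group, so the image lies in $B$ and is abelian. Together with Lemma~\ref{lem:N}, this gives
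$$
N(G_{p,k})=G_{p,k}'=\pi B.
$$
This subgroup is abelian, and it is not central since $k\ge 3$.
\end{example}

\section{An amalgam of triangle groups}\label{sec:K}
In this section $A$ is a finite abelian group, $\Gamma$ is a non-trivial subgroup of $\Aut(A)$, and $a\in A$ is an element whose $\Gamma$-orbit generates $A$. Note that $a\neq 1$. We construct a perfect group $K$ that contains $A$ as a central subgroup, carries an action of $\Gamma$, and has very few endomorphisms. We fix distinct odd primes $l,m,n$ that do not divide $|A|\,|\Gamma|$.

\subsection{Triangle groups}
Let $\Lambda^*$ be the group generated by the reflections in the sides of a hyperbolic triangle with angles $\pi/l$, $\pi/m$, $\pi/n$. Its orientation-preserving subgroup, of index two, is
$$
\Lambda=\langle x,y,z\mid x^l=y^m=z^n=xyz=1\rangle .
$$
The non-trivial finite subgroups of $\Lambda$ are cyclic of order $l$, $m$ or $n$. Every action of $\Lambda$ on a tree without inversions fixes a vertex \cite[I.6.3.5]{Ser80}. A subgroup $F$ of $\Lambda^*$ is \emph{malnormal} if $F\cap\lambda F\lambda^{-1}=1$ for all $\lambda\in\Lambda^*\smallsetminus F$.

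\begin{lemma}\label{lem:triangle}
The following hold:
\begin{itemize}
\item[{\rm (i)}] The group $\Lambda$ is perfect, and every homomorphism from $\Lambda$ to a group without elements of order $l$ is trivial.
\item[{\rm (ii)}] Every non-trivial endomorphism of $\Lambda$ is conjugation by an element of $\Lambda^*$.
\item[{\rm (iii)}] For every $s\ge 1$, the group $\Lambda$ contains a free subgroup of rank $s$ that is malnormal in $\Lambda^*$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $l,m,n$ are distinct primes, the relations force $x=y=z=1$ in any quotient that is abelian or in which $x=1$. This proves (i).

The image $\Lambda_1$ of a non-trivial endomorphism is a non-trivial perfect group. Subgroups of infinite index in $\Lambda$ are free products of cyclic groups \cite{HKS72}, so $\Lambda_1$ has finite index. The quotient of the hyperbolic plane by $\Lambda_1$ is then a closed orientable orbifold. As $\Lambda_1$ is perfect, the genus is zero and the orders of the cone points are pairwise coprime. These orders belong to $\{l,m,n\}$, and a hyperbolic orbifold of genus zero has at least three cone points. So the signature is $(l,m,n)$, and comparing areas gives $\Lambda_1=\Lambda$. Finitely generated linear groups are Hopfian, so the endomorphism is an automorphism. Every automorphism of $\Lambda$ is induced by a homeomorphism of the quotient orbifold \cite{Mac67}. Up to isotopy, the only homeomorphisms of a sphere with three cone points of distinct orders are the identity and the reflection. This proves (ii).

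By \cite[Theorem 2.24 and Proposition 4.33]{DGO17}, a non-elementary hyperbolic group without non-trivial finite normal subgroups contains, in every finite rank, a free subgroup that meets each of its conjugates by outside elements in a finite set. Such a subgroup is malnormal, being torsion-free. We apply this to $\Lambda^*$ in rank $s+1$. Since $\Lambda$ has index two, the basis can be changed so that at least $s$ of its elements lie in $\Lambda$. These generate a free factor, and free factors are malnormal. This proves (iii).
\end{proof}

Now let $E$ be the group generated by $A$ and elements $x,y,z$, subject to the relations
$$
A \text{ is central},\qquad x^l=y^m=z^n=1,\qquad xyz=a.
$$
Let $E^\circ$ be the normal closure of $x$ in $E$.

\begin{lemma}\label{lem:E}
The group $E$ is a central extension of $\Lambda$ by $A$, and this extension does not split. Moreover, $E^\circ$ contains $y$, $z$ and $a$.
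\end{lemma}
\begin{proof}
The preimage of $\Lambda$ in the universal cover of $\mathrm{PSL}_2(\mathbb{R})$ is a central extension of $\Lambda$ by an infinite cyclic group $\langle\omega\rangle$. It contains lifts of the generators that satisfy $\tilde x^l=\tilde y^m=\tilde z^n=\tilde x\tilde y\tilde z=\omega$ \cite[\S3]{Mil75}. Enlarge the central subgroup $\langle\omega\rangle\cong\Z$ to $\mathbb{Q}$, and multiply the three lifts by $\omega^{-1/l}$, $\omega^{-1/m}$ and $\omega^{-1/n}$. We obtain elements of orders $l,m,n$ whose product $\omega^{1-1/l-1/m-1/n}$ is central and of infinite order. Hence $xyz$ has infinite order in
$$
U=\langle x,y,z\mid x^l=y^m=z^n=1,\ xyz \text{ is central}\rangle .
$$
Since $E=(A\times U)/\langle(a^{-1},xyz)\rangle$, the group $A$ embeds in $E$, with quotient $\Lambda$.

As $|A|$ is prime to $lmn$, the elements $x,y,z$ of $E$ are the only lifts of the generators of $\Lambda$ that have orders $l,m,n$. Their product is $a\ne1$, so there is no section. Finally, in $E/E^\circ$ we have $yz=a$. So $y,z,a$ commute there, and they are trivial because their orders are pairwise coprime.
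\end{proof}

\subsection{The group $K$}
Choose a free subgroup $F\subset\Lambda$, malnormal in $\Lambda^*$, with a basis $\{t_\gamma\}$ indexed by $\gamma\in\Gamma$. By lifting this basis, we identify the preimage of $F$ in $E$ with $A\times F$. Let $\Gamma$ act on $A$ in the given way and on $F$ by $\delta(t_\gamma)=t_{\delta\gamma}$. We form the amalgam
$$
M=E\ast_{A\times F}\bigl((A\times F)\rtimes\Gamma\bigr).
$$

\begin{definition}
The group $K$ is the kernel of the retraction $M\to\Gamma$ that is trivial on $E$. Thus $M=K\rtimes\Gamma$, and $\Gamma$ acts on $K$ by conjugation.
\end{definition}

The group $K$ is generated by the subgroups $E_\gamma=\gamma E\gamma^{-1}$ for $\gamma\in\Gamma$. Each of them contains $A$ as a central subgroup, so $A$ is central in $K$. The action of $\Gamma$ on $K$ extends the given action on $A$. Since $K$ has finite index in $M$, it is finitely presented.

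\begin{lemma}\label{lem:gen}
The group $K$ is generated by elements of order $l$, and it is perfect.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:E}, the subgroup generated by the groups $\gamma E^\circ\gamma^{-1}$ contains all the elements $\gamma(a)$, hence it contains $A$. It therefore contains every $E_\gamma=A\cdot\gamma E^\circ\gamma^{-1}$ and is equal to $K$. So $K$ is generated by conjugates of $x$ in $M$. In an abelian quotient of $E$, the relation $xyz=a$ between elements of coprime orders forces $x=1$. Hence all these generators lie in $K'$.
\end{proof}

\subsection{Endomorphisms of $K$}
We write $\ol K=K/A$ and
$$
\ol M=M/A=\ol K\rtimes\Gamma=\Lambda\ast_F(F\rtimes\Gamma),
\qquad \Lambda_\gamma=\gamma\Lambda\gamma^{-1}.
$$
Note that $F\rtimes\Gamma$ is the free product $\langle t_1\rangle\ast\Gamma$, where $t_\gamma=\gamma t_1\gamma^{-1}$.

Let $T$ be the Bass--Serre tree of $\ol M$ \cite[I.4]{Ser80}. It has adjacent vertices $u$ and $v$ with stabilizers $F\rtimes\Gamma$ and $\Lambda$. We call the vertices in the orbit of $u$ \emph{black} and those in the orbit of $v$ \emph{white}. Every edge joins a black vertex to a white one, and the neighbours of $u$ are the vertices $\gamma v$ for $\gamma\in\Gamma$. The stabilizers of white vertices lie in $\ol K$.

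\begin{lemma}\label{lem:tree}
The following hold:
\begin{itemize}
\item[{\rm (i)}] A non-trivial element of $\ol M$ fixes at most one black vertex.
\item[{\rm (ii)}] Every non-trivial homomorphism $f\colon\Lambda\to\ol M$ has the form $c_\mu\theta$ with $\mu\in\ol M$ and $\theta\in\Aut(\Lambda)$. Its image is the stabilizer of the white vertex $\mu v$ and fixes no other vertex.
\item[{\rm (iii)}] Every finite subgroup of $\ol M$ of order prime to $lmn$ is conjugate to a subgroup of $\Gamma$ by an element of $\ol K$.
\end{itemize}
\end{lemma}
\begin{proof}
An element that fixes two black vertices fixes the path between them, hence two distinct edges at some white vertex. It is then conjugate into $F\cap\lambda F\lambda^{-1}$ for some $\lambda\in\Lambda\smallsetminus F$, so it is trivial. This proves (i).

The image of $f$ fixes a vertex. Since $F\rtimes\Gamma$ has no element of order $l$, this vertex is white by Lemma~\ref{lem:triangle}(i). Lemma~\ref{lem:triangle}(ii) now gives the form of $f$. The image has torsion and the edge stabilizers are free, so the fixed vertex is unique. This proves (ii).

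A finite subgroup fixes a vertex. If this vertex is white and the order is prime to $lmn$, the subgroup is trivial. If it is black, the subgroup is conjugate into $\langle t_1\rangle\ast\Gamma$, hence into $\Gamma$. Since $\ol M=\Gamma\ol K$, the conjugating element can be taken in $\ol K$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $\varphi$ be an endomorphism of $K$.
\begin{itemize}
\item[{\rm (i)}] If $\varphi$ is trivial on $A$, then $\varphi$ is trivial.
\item[{\rm (ii)}] If $\varphi$ is the identity on $A$ and commutes with the action of a non-trivial subgroup $\Gamma_0$ of $\Gamma$, then $\varphi$ is the identity.
\end{itemize}
\end{proposition}
\begin{proof}
(i) For $\gamma\in\Gamma$, the restriction of $\varphi c_\gamma$ to $E$ induces a homomorphism $f\colon\Lambda\to K$. Let $\ol f$ be its composite with $K\to\ol K$. Suppose that $\ol f$ is non-trivial. Write $\ol f=c_\mu\theta$ as in Lemma~\ref{lem:tree}(ii), and lift $\mu$ to $\tilde\mu\in M$. Then $c_{\tilde\mu}^{-1}f\theta^{-1}$ is a section of $E\to\Lambda$, contrary to Lemma~\ref{lem:E}. So $f$ takes values in $A$, and it is trivial because $\Lambda$ is perfect. Thus $\varphi$ is trivial on every $E_\gamma$.

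(ii) Let $\ol\varphi$ be the induced endomorphism of $\ol K$. It is non-trivial on each $\Lambda_\gamma$. Indeed, otherwise $\varphi(E_\gamma)\subset A$, so $\varphi$ would kill $\gamma x\gamma^{-1}$ and hence its normal closure, which contains $\gamma(a)\ne1$. By Lemma~\ref{lem:tree}(ii), $\ol\varphi$ maps $\Lambda_\gamma$ isomorphically onto the stabilizer of a unique white vertex $w_\gamma$. Equivariance gives
$$
w_{\delta\gamma}=\delta w_\gamma\qquad\text{for }\delta\in\Gamma_0 .
$$
A non-trivial element of $\Gamma$ fixes no white vertex, so the $w_\gamma$ are not all equal. The subtree $S$ that they span therefore contains a black vertex, and it is invariant under $\Gamma_0$.

The group $F$ lies in every $\Lambda_\gamma$, so the non-trivial group $\ol\varphi(F)$ fixes $S$ pointwise. By Lemma~\ref{lem:tree}(i), $S$ has exactly one black vertex. This vertex is fixed by $\Gamma_0$, and so is $u$. By Lemma~\ref{lem:tree}(i) again, the two are equal. It follows that
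$$
\ol\varphi(F)\subset (F\rtimes\Gamma)\cap\ol K=F,
$$
and that each $w_\gamma$ is adjacent to $u$, say $w_\gamma=\delta_\gamma v$ with $\delta_\gamma\in\Gamma$.

Now $c_{\delta_\gamma}^{-1}\,\ol\varphi\,c_\gamma$ restricts to an automorphism of $\Lambda$ that maps $F$ into $F$. By Lemma~\ref{lem:triangle}(ii) it is conjugation by some $\lambda_\gamma\in\Lambda^*$, and $\lambda_\gamma\in F$ by malnormality. So $\ol\varphi$ agrees on $\Lambda_\gamma$ with conjugation by
$$
\mu_\gamma=\delta_\gamma\lambda_\gamma\gamma^{-1}\in F\rtimes\Gamma .
$$
All the $\mu_\gamma$ induce the same map on $F$. The centralizer of $F$ in $\langle t_1\rangle\ast\Gamma$ is trivial, since an element commuting with $t_1$ is a power of $t_1$ and $F$ has rank at least two. Hence the $\mu_\gamma$ are all equal to one element $\mu$, and $\ol\varphi=c_\mu$ on $\ol K$.

Regard $F\rtimes\Gamma$ as a subgroup of $M$. The map $g\mapsto\varphi(g)c_\mu(g)^{-1}$ takes values in the central subgroup $A$, so it is a homomorphism $K\to A$. It is trivial by Lemma~\ref{lem:gen}, and thus $\varphi=c_\mu$ on $K$. Write $\mu=f\delta$ with $f\in F$ and $\delta\in\Gamma$. Then $\varphi$ acts on $A$ as $\delta$, so $\delta=1$. Since $c_f$ commutes with $\Gamma_0$ and $F$ has trivial centre, $f$ is fixed by $\Gamma_0$. But a non-trivial element of $\Gamma$ permutes the basis of $F$ without fixed points, so it fixes no non-empty reduced word. Hence $f=1$.
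\end{proof}

\section{Infinite localizations of finite groups}
We now attach the group $K$ to a finite group and apply Proposition~\ref{prop:converse}.

\subsection{A module over the monoid of endomorphisms}\label{ss:H}
Let $G$ be a finite group, and let $A\subset N(G)$ be an abelian subgroup that is characteristic in $G$ and not central. Choose a non-central element $a\in A$. Replacing $A$ by the subgroup generated by the $\Aut(G)$-orbit of $a$, we may assume that this orbit generates $A$.

Let $\Gamma$ be the image of $\Aut(G)$ in $\Aut(A)$, and let $\Gamma_0\subset\Gamma$ be the image of the inner automorphisms. Thus $\Gamma_0=G/C$, where $C$ is the centralizer of $A$ in $G$. Since $A$ is not central, $\Gamma_0\neq1$. We choose $l,m,n$ not dividing $|G|\,|\Gamma|$, and we let $K$ be the group of Section~\ref{sec:K}.

The group $G$ acts on $K$ through $\Gamma_0$. The subgroup $A$ of $G$ acts trivially, the subgroup $A$ of $K$ is central, and $G$ acts in the same way on both copies of $A$. Hence $\{(b^{-1},b)\mid b\in A\}$ is a normal subgroup of $K\rtimes G$, and we define
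$$
H=(K\rtimes G)/\{(b^{-1},b)\mid b\in A\}.
$$
Both $K$ and $G$ embed in $H$, with $H=KG$ and $K\cap G=A$. The subgroup $C$ commutes with $K$, so it is normal in $H$. We have
\begin{equation}\label{eq:quot}
H/K=G/A,\qquad H/C=\ol K\rtimes\Gamma_0\subset\ol M .
\end{equation}

\begin{lemma}\label{lem:module}
Let $R=\End(G)(1)$. The group $H$ is an $R$-module, and the inclusion $\eta\colon G\to H$ is a map of $R$-modules.
\end{lemma}
\begin{proof}
For $r\in R$, $h\in K$ and $g\in G$, we set
$$
\tilde r(hg)=
\begin{cases}
\ol r(h)\,r(g) & \text{if $r$ is an automorphism,}\\
r(g) & \text{if $r$ is singular,}
\end{cases}
$$
where $\ol r\in\Gamma$ is the restriction of $r$ to $A$. In the first case, if $g$ acts on $K$ as $\delta\in\Gamma_0$, then $r(g)$ acts as $\ol r\delta\ol r^{-1}$. So the formula defines an automorphism of $K\rtimes G$. It descends to $H$ because $\ol r$ and $r$ agree on $A$. In the second case $r$ kills $A$, and $\tilde r$ is the composite $H\to G/A\to G\subset H$. In both cases $\tilde r$ extends $r$. The assignment $r\mapsto\tilde r$ respects composition, since the singular endomorphisms form an ideal of $R$.
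\end{proof}

\subsection{Uniqueness of the module structure}
The following is our main result.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group. Suppose that $N(G)$ contains an abelian subgroup that is characteristic in $G$ and not central. Then there is an injective localization $\eta\colon G\to H$ such that $H$ is finitely presented and contains a non-abelian free subgroup.
\end{theorem}
\begin{proof}
Let $H$ be the group of Section~\ref{ss:H}. It contains the finitely presented group $K$ with finite index, and it contains $F$. We check the two conditions of Proposition~\ref{prop:converse}.

The map $\beta$ is surjective in valence one by Lemma~\ref{lem:module}. To see that it is injective, let $\varphi$ be an endomorphism of $H$ that extends $r\in R$. We have to show that $\varphi=\tilde r$. The group $K$ is generated by elements of order $l$, and $H/K$ has no such elements. Hence $\varphi(K)\subset K$.

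If $r$ is singular, then $\varphi$ is trivial on $A$. By Proposition~\ref{prop:rigid}(i) it is trivial on $K$, so $\varphi=\tilde r$. If $r$ is an automorphism, then $\tilde r^{-1}\varphi$ is the identity on $G$. Its restriction to $K$ is therefore the identity on $A$ and commutes with the action of $\Gamma_0$. By Proposition~\ref{prop:rigid}(ii) this restriction is the identity, and again $\varphi=\tilde r$.

Finally, let $f\colon G\to H$ be any homomorphism. By \eqref{eq:quot}, the image of $f(G)$ in $H/C$ is a finite subgroup of $\ol M$ of order prime to $lmn$. By Lemma~\ref{lem:tree}(iii), an element of $\ol K$ conjugates it into
$$
\Gamma\cap(\ol K\rtimes\Gamma_0)=\Gamma_0 .
$$
The preimage of $\Gamma_0$ in $H$ is $G$. Hence $f(G)$ is conjugate in $H$ to a subgroup of $G$.
\end{proof}

\begin{example}
Let $G$ be the generalized quaternion group of order $16$. Then $A=G'$ is cyclic of order four, and $\Gamma=\Gamma_0=\{\pm1\}$. We may take $(l,m,n)=(3,5,7)$. The group $K$ is an amalgam of two copies of $E$ along $A\times F$, where $F$ has rank two. The cyclic subgroup of order eight of $G$ commutes with $K$. The remaining elements of $G$ interchange the two copies of $E$ and invert $A$.
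\end{example}

\begin{remark}
The prime orders of elements of $H$ are $l$, $m$, $n$ and the prime divisors of $|G|$. By varying $l,m,n$ we obtain infinitely many non-isomorphic localizations of $G$.
\end{remark}

\section{Localization of nilpotent groups and spaces}

\subsection{Finite $p$-groups}
Theorem~\ref{thm:main} and Example~\ref{ex:groups} together answer both of Farjoun's questions on groups.

\begin{corollary}\label{cor:main}
For every prime $p$ and every $k\ge3$, the group $G_{p,k}$, of order $p^{k+1}$ and class $k$, has an injective localization $G_{p,k}\to H$ in which $H$ contains a non-abelian free subgroup. In particular, a localization of a finite $p$-group need not be surjective, and its target need not be finite, nilpotent or soluble. \qed
\end{corollary}

\begin{remark}
The case $k=3$ should be compared with \cite{Asc04}. We have not been able to consult that paper, whose results are, as we recall, sometimes quoted as covering all groups of class three. Corollary~\ref{cor:main} shows that such a statement needs an additional hypothesis.
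\end{remark}

The hypothesis of Theorem~\ref{thm:main} accounts for all failures of surjectivity, in the following sense. The proof uses the injectivity of $\beta$ to compare pairs of endomorphisms. It elaborates the argument known in class two \cite{Lib00a}, \cite{Cas00}.

\begin{theorem}\label{thm:char}
For a finite $p$-group $G$, the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] Every localization of every quotient of $G$ is surjective.
\item[{\rm (ii)}] Every localization of every quotient of $G$ has nilpotent target.
\item[{\rm (iii)}] For every quotient $Q$ of $G$, the subgroup $N(Q)$ is central in $Q$.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iii) by Lemma~\ref{lem:N} and Theorem~\ref{thm:main}.

Condition (iii) is inherited by quotients. So it remains to fix a localization functor $L$ and to show, by induction on $|G|$, that $\eta\colon G\to H=LG$ is surjective whenever $G$ satisfies (iii). This is clear for $G=1$, so let $G\ne1$. Every homomorphism from $G$ to a local group kills $\ker\eta$. Hence $G/\ker\eta\to H$ is the $L$-localization of $G/\ker\eta$, and we are done by induction unless $\eta$ is injective. From now on we regard $G$ as a subgroup of $H$ and write $N=N(G)$.

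We first show that $G/N$ is local. This is clear if $N=G$. Otherwise $|G|>p$, since $N(\Z/p)=\Z/p$. Any proper quotient of $G$ that embeds in $G$ is local: its localization map is surjective by induction, and it is injective because the group embeds in the local group $H$. This applies to $\Z/p$ and to the image of each singular endomorphism. The product $P$ of these images is a local finite $p$-group, and $G/N$ embeds in $P$. Every subgroup of $P$ is obtained from $P$ by repeatedly taking the kernel of a homomorphism to $\Z/p$. So $G/N$ is local.

The projection $G\to G/N$ therefore extends to $H$. Let $J$ be the kernel of this extension, so that $H=JG$ and $J\cap G=N$. We prove by induction on $i$ that $Z_i(G)$ commutes with $J$. Suppose that this holds for $i$, and let $g\in Z_{i+1}(G)$. Define
$$
\varphi(jx)=j\,gxg^{-1}\qquad\text{for } j\in J,\ x\in G.
$$
This is well defined because $N$ is central in $G$. It is a homomorphism because $x$ and $gxg^{-1}$ differ by an element of $Z_i(G)$, and so induce the same automorphism of $J$. Both $\varphi$ and conjugation by $g$ in $H$ extend the endomorphism $c_g$ of $G$. They are equal by Proposition~\ref{prop:transfer}, so $g$ commutes with $J$.

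Thus $G$ commutes with $J$. For $j\in J$, the automorphism $c_j$ of $H$ extends $\id_G$, so $J$ is central in $H$. With $e=|G|$, the formula $jx\mapsto j^{1+e}x$ now defines an endomorphism of $H$ that extends $\id_G$. Hence $j^e=1$ for all $j\in J$. It follows that $G$ is normal in $H$ and that $H/G\cong J/N$ is an abelian $p$-group of finite exponent. If this group were non-trivial, it would map onto $\Z/p$, which embeds in $H$. We would obtain a non-trivial endomorphism of $H$ that extends the trivial endomorphism of $G$, contrary to Proposition~\ref{prop:transfer}. So $H=G$.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:N}, all finite $p$-groups of class at most two satisfy (iii). So neither the class $3$ nor the order $p^4$ in Corollary~\ref{cor:main} can be lowered. The class alone does not decide the matter. A non-abelian dihedral $2$-group has an endomorphism whose kernel is the centre, and its quotients are dihedral or abelian. Hence all localizations of dihedral $2$-groups are surjective.
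\end{remark}

\subsection{Nilpotent spaces}
For a map of spaces $f\colon X\to Y$, a space $W$ is \emph{$f$-local} if $\map(Y,W)\to\map(X,W)$ is a weak equivalence of derived mapping spaces. We denote by $L_f$ the associated homotopical localization functor \cite{Far96}.

\begin{corollary}
For every prime $p$ there are a nilpotent space $X$, whose only non-trivial homotopy group is a fundamental group of order $p^4$, and a map $f$ such that $L_fX$ is not nilpotent.
\end{corollary}
\begin{proof}
Let $\eta\colon G\to H$ be the localization of $G=G_{p,3}$ given by Corollary~\ref{cor:main}. Take $X=BG$ and $f=B\eta$. Evaluation at the base point gives fibrations $\map(BH,BH)\to BH$ and $\map(BG,BH)\to BH$. Their fibres are weakly equivalent to the sets $\Hom(H,H)$ and $\Hom(G,H)$, and $f$ induces the bijection $\eta^*$ between them. Hence $BH$ is $f$-local. Since $f$ is an $L_f$-equivalence, $L_fBG\simeq BH$, and the fundamental group of this space is not nilpotent.
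\end{proof}

\begin{remark}
The construction depends on the fundamental group. It does not decide Farjoun's related question of whether homotopical localizations preserve simply connected spaces.
\end{remark}

\end{document}
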